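\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\STSP}{\mathrm{STSP}}
\newcommand{\ATSP}{\mathrm{ATSP}}
\newcommand{\CUT}{\mathrm{CUT}}
\newcommand{\COR}{\mathrm{COR}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}

\title[Facets of traveling salesman and cut polytopes]{Counting the Facets of Traveling Salesman and Cut Polytopes via Triangulated Cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
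\keywords{Traveling salesman polytope, cut polytope, $0/1$-polytope, number of facets, regular triangulation, tropical duality, Cayley embedding.}

\begin{document}

\begin{abstract}
The facets of the traveling salesman polytopes have been studied since the 1950s and have been enumerated for small numbers of cities. We determine the asymptotics of the logarithm of their number. On $n$ cities, the symmetric polytope has $n^{(1/2+o(1))n^2}$ facets and the asymmetric polytope has $n^{(1+o(1))n^2}$ facets. We also show that the cut polytope of the complete graph on $n$ nodes has $n^{\Theta(n^2)}$ facets. All three numbers are superexponential in the dimension. The facets come from many cubes that are triangulated by one common height function: each choice of one tropical vertex per cube gives a different facet.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about a basic question of polyhedral combinatorics (Problem~\ref{prob:main} below): how many inequalities are needed to describe the convex hull of all tours on $n$ cities, or of all cuts on $n$ nodes? Since the work of Dantzig, Fulkerson and Johnson~\cite{DFJ}, such inequalities have been the main tool for solving traveling salesman problems exactly, and many families of them have been found. We count them up to a factor $1+o(1)$ in the exponent for tours, and up to a constant factor in the exponent for cuts.

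\subsection{Traveling salesman polytopes and cut polytopes}

The \emph{symmetric traveling salesman polytope} $\STSP_n$ is the convex hull of the incidence vectors of the Hamiltonian cycles of the complete graph $K_n$. The \emph{asymmetric traveling salesman polytope} $\ATSP_n$ is defined in the same way from the directed Hamiltonian cycles of the complete digraph. In both cases we call the cycles \emph{tours}. The \emph{cut polytope} $\CUT_n$ is the convex hull of the incidence vectors of the cuts of $K_n$. The dimensions of these three polytopes are asymptotic to $n^2/2$, $n^2$ and $n^2/2$.

We write $f(P)$ for the number of facets of a polytope $P$. For $n=6,7,8,9$, the numbers $f(\STSP_n)$ are
\[
100,\qquad 3\,437,\qquad 194\,187,\qquad 42\,104\,442,
\]
and $f(\STSP_{10})$ exceeds $5\cdot 10^{10}$; see Christof and Reinelt~\cite{CR}. The book of Deza and Laurent~\cite{DL} gives the corresponding data for $\CUT_n$, together with the main known families of facets.

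The classical families are small on the scale that concerns us. There are $2^{O(n\log n)}$ comb inequalities~\cite{GP} for $\STSP_n$, and $2^{O(n^2)}$ hypermetric facets of $\CUT_n$. The full descriptions are known to be complicated in several senses. Karp and Papadimitriou~\cite{KP} showed that they cannot be recognized in $\mathrm{NP}$ unless $\mathrm{NP}=\mathrm{coNP}$. Billera and Sarangarajan~\cite{BS} showed that every $0/1$-polytope is a face of some $\ATSP_n$. The lower bounds on extension complexity of Fiorini et al.~\cite{FMPTW} and Rothvoss~\cite{Ro} also bound the number of facets from below. However, extension complexity never exceeds the number of vertices, which is at most $n!$ here.

\subsection{The number of facets}

Ziegler~\cite[Section 4]{Zi} discussed the cut polytopes as natural candidates for $0/1$-polytopes with very many facets. We consider the following problem.

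\begin{problem}\label{prob:main}
Determine the growth of $f(\STSP_n)$, $f(\ATSP_n)$ and $f(\CUT_n)$. In particular, are these numbers superexponential in the dimension?
\end{problem}

More is known when the polytope may be chosen freely. Fleiner, Kaibel and Rote~\cite{FKR} proved that a $d$-dimensional $0/1$-polytope has $O((d-2)!)$ facets. B\'ar\'any and P\'or~\cite{BP} found random $0/1$-polytopes with superexponentially many facets, and Gatzouras, Giannopoulos and Markoulakis~\cite{GGM} raised their bound to $d^{(1/2-o(1))d}$. Recently Castillo and Ferroni~\cite{CF} used hypersimplices and permutahedra to construct $0/1$-polytopes with $(d-O(\log d))!$ facets.

These results do not answer Problem~\ref{prob:main}. The standard ways of embedding a $0/1$-polytope as a face spend at least one city or node on each coordinate, so they cannot produce more than $n!$ facets. We are not aware of an earlier lower bound for any of the three polytopes that is superexponential in the dimension. Our answer is as follows.

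\begin{theorem}[{\bf Numbers of facets}]\label{thm:main}
As $n\to\infty$, the following estimates hold.
\begin{enumerate}
\item {\bf (Theorem~\ref{thm:tsp})} $\ln f(\STSP_n)=\frac12n^2\ln n+O(n^2\ln\ln n)$.
\item {\bf (Theorem~\ref{thm:tsp})} $\ln f(\ATSP_n)=n^2\ln n+O(n^2\ln\ln n)$.
\item {\bf (Theorem~\ref{thm:cut})} $\frac14n^2\ln n-O(n^2)\le\ln f(\CUT_n)\le\frac34n^2\ln n+O(n^2)$.
\end{enumerate}
\end{theorem}

In terms of its dimension $d$, each traveling salesman polytope thus has $d^{(1/2+o(1))d}$ facets. The estimates remain true if facets are counted up to relabeling of the cities or nodes.

Our method comes from the realization of the $s$-permutahedron by Gonz\'alez D'Le\'on, Morales, Philippe, Tamayo Jim\'enez and Yip~\cite{GMPTY}. They triangulate a Cayley embedding of cubes with an explicit height function, and use tropical duality to turn each simplex into a point with explicit coordinates. We use such points as coefficient vectors of inequalities. If many cubes share one height function, then a point can be chosen in each cube independently, and the numbers of choices multiply. Only the simplest triangulation in~\cite{GMPTY} is needed. The work lies in fitting about $n$ cubes, each of dimension about $n$, into a single polytope on $n$ cities or nodes.

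Two further ingredients have predecessors. Obtaining facets from permutations at the cost of logarithmically many extra coordinates is the idea of~\cite{CF}. Encoding Boolean constraints in faces of $\ATSP_n$ goes back to~\cite{BS}; see also Maksimenko~\cite{Ma}. We prove the versions that we use.

\medskip
\noindent{\bf Structure of the paper.}
Section~\ref{sec:cubes} recalls the triangulation of the cube and gives two tools for counting facets, one of which yields all the upper bounds. Section~\ref{sec:tsp} proves the lower bounds for tours. Section~\ref{sec:cut} proves the lower bound for cuts and applies it to Bell inequalities. Section~\ref{sec:further} lists some remaining questions.

\section{Triangulated cubes and numbers of facets}\label{sec:cubes}

\subsection{Background on the staircase triangulation and its tropical dual}

Let $B$ be a set of size $b$, and write $[b]=\{1,\dots,b\}$. We identify subsets of $B$ with vertices of the cube $[0,1]^B$. For $a\in\RR^B$ and $X\subseteq B$ we put $a(X)=\sum_{e\in X}a(e)$. An \emph{ordering} of $B$ is a bijection $\pi\colon B\to[b]$. Its \emph{prefixes} are the sets $\pi^{-1}([k])$ for $0\le k\le b$.

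The prefixes of $\pi$ span a simplex $\Delta_\pi$, and these $b!$ simplices form the \emph{staircase triangulation} of the cube. In the language of~\cite{GMPTY}, the cube is the flow polytope of the oruga graph, and this is its Danilov--Karzanov--Koshevoy triangulation~\cite{DKK}. The following classical description of the permutahedron is immediate.

\begin{lemma}\label{lem:staircase}
For every ordering $\pi$ of $B$ and every $X\subseteq B$ we have $\pi(X)\ge\binom{|X|+1}{2}$, with equality if and only if $X$ is a prefix of $\pi$.
\end{lemma}

Thus the height function $h(X)=-\binom{|X|+1}{2}$ induces the staircase triangulation. The point $a=\pi$ is the vertex dual to $\Delta_\pi$ in the tropical hypersurface of $\min_X(h(X)+a(X))$. Up to conventions, this is the case $s=(1,\dots,1)$ of the coordinates in~\cite[Section 5.2]{GMPTY}.

\subsection{Two tools for counting facets}

If $Q$ is a face of $P$, then every facet of $Q$ is the intersection of $Q$ with a facet of $P$. Hence
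\begin{equation}\label{eq:face}
f(Q)\le f(P).
\end{equation}
The next lemma counts facets without identifying them.

\begin{lemma}\label{lem:separate}
Let $Q$ be a polytope with a vertex $v$. Let $(F_\pi)_{\pi\in\Pi}$ be affine functions that are nonnegative on $Q$ and positive at $v$, and let $Q_\pi=\{x\in Q\mid F_\pi(x)=0\}$. Suppose that for all $\pi\ne\pi'$, every affine function vanishing on $Q_\pi\cup Q_{\pi'}$ also vanishes at $v$. Then $f(Q)\ge|\Pi|$.
\end{lemma}

\begin{proof}
The face $Q_\pi$ is the intersection of the facets containing it, so one of these facets misses $v$. If the same facet served for $\pi\neq\pi'$, its defining function would vanish on $Q_\pi\cup Q_{\pi'}$ and not at $v$.
\end{proof}

For upper bounds we use a standard volume argument, see~\cite{Zi,FKR}.

\begin{lemma}\label{lem:volume}
A full-dimensional lattice polytope $P\subseteq\RR^d$ satisfies $f(P)\le(d+1)!\,\vol(P)$, where $\vol$ is the Euclidean volume.
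\end{lemma}

\begin{proof}
A triangulation of $P$ using only its vertices has at most $d!\,\vol(P)$ maximal simplices. Each has $d+1$ facets, and each facet of $P$ contains one of these.
\end{proof}

\begin{proposition}\label{prop:upper}
If $P$ is $\STSP_n$ or $\ATSP_n$ and $d=\dim P$, then $f(P)\le(d+1)n^d$. Moreover, $\ln f(\CUT_n)\le\frac34n^2\ln n+O(n^2)$.
\end{proposition}

\begin{proof}
Choose $d$ coordinates such that the projection onto them is injective on the affine hull of $P$. A tour has $n$ edges, so the image of $P$ lies in the simplex $\{x\ge0,\ \sum x_i\le n\}$, of volume $n^d/d!$. Lemma~\ref{lem:volume} gives the first claim.

Let $\mathcal E_k\subseteq\RR^{\binom k2}$ be the set of positive semidefinite $k\times k$ matrices with unit diagonal. The map $x_{ij}\mapsto1-2x_{ij}$ sends $\CUT_n$ into $\mathcal E_n$. The columns $z$ that extend a positive definite $M\in\mathcal E_k$ to an element of $\mathcal E_{k+1}$ form the ellipsoid $z^TM^{-1}z\le1$. Since $\det M\le1$, its volume is at most that of the unit ball of $\RR^k$, which is at most $(18/k)^{k/2}$. Therefore
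\[
\ln\vol(\CUT_n)\le\sum_{k=1}^{n-1}\frac k2\ln\frac{18}{k}=-\frac14n^2\ln n+O(n^2).
\]
The polytope $\CUT_n$ has full dimension $d=\binom n2$, and $\ln(d+1)!=n^2\ln n+O(n^2)$. We conclude by Lemma~\ref{lem:volume}.
\end{proof}

\section{Facets of the traveling salesman polytopes}\label{sec:tsp}

We treat the symmetric and the asymmetric case together. Almost all edges will be partitioned into large matchings, and each matching will play the role of a cube. A set of $o(n)$ cities will simulate a Boolean circuit that prescribes the endpoints of the edges in use and supplies the height function.

\subsection{Background on circuits and set partitioning}

A \emph{circuit} is made of NAND gates with two inputs, and its \emph{size} is the number of its inputs and gates. A \emph{set partitioning system} is a system of equations $\xi_{a_1}+\dots+\xi_{a_c}=1$ in $0/1$-variables. We require that each equation has $c\ge2$ distinct variables and that each variable occurs in some equation. The \emph{size} of the system is the total number of occurrences of variables.

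Translating circuits into such systems is standard. We add a switch that turns off all outputs. It will let us cancel the contribution of the internal wires.

\begin{lemma}\label{lem:circuit}
Let $Y\subseteq\{0,1\}^J$ be the set of output vectors of a circuit of size $S$, and assume that $0\in Y$. There is a set partitioning system of size $O(S+J)$, with distinguished variables $z_j,\bar z_j$ for $j\in[J]$, such that:
\begin{enumerate}
\item[(a)] every solution satisfies $z\in Y$ and $\bar z_j=1-z_j$ for all $j$;
\item[(b)] for each $y\in Y$ there are solutions $\xi^0(y)$ with $z=0$ and $\xi^1(y)$ with $z=y$, and the map $y\mapsto\xi^1(y)-\xi^0(y)$ is the restriction of an affine map.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y_1,\dots,y_J$ be the output wires. Add an input $\mu$ and AND gates computing $z_j=\mu\wedge y_j$. Take one variable for each wire. For a gate with inputs $x,x'$ and output $x''=G(x,x')$, take four more variables $g_{00},g_{01},g_{10},g_{11}$ and the equations
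\[
\sum_{i,i'}g_{ii'}=1,\qquad x+g_{00}+g_{01}=1,\qquad x'+g_{00}+g_{10}=1,\qquad x''+\sum_{G(i,i')=0}g_{ii'}=1.
\]
Finally add the equations $z_j+\bar z_j=1$. The solutions are exactly the evaluations of the enlarged circuit, which gives (a).

For (b), fix an input with output $y$, and let $\xi^\mu(y)$ be the resulting solution for $\mu=0,1$. The variables of the original circuit agree in these two solutions. Every other variable depends only on $\mu$ and on at most one bit $y_j$. Each coordinate of $\xi^1(y)-\xi^0(y)$ is therefore a function of at most one bit of $y$, and such a function is affine.
\end{proof}

\subsection{Bundles and requests}

Fix an even integer $\ell\ge4$ and an integer $p\ge2$, and put $N=\ell^2p$. The \emph{main cities} are the integers $0,\dots,N-1$. Write a main city as
\[
u=t+p(i+\ell j),\qquad 0\le t<p,\quad 0\le i,j<\ell.
\]
We call $t$ its \emph{class} and $j$ its \emph{position}. The $\ell$ cities with given $t$ and $i$ form the \emph{ring} $R_{t,i}$. In each ring, the cities in positions $2a$ and $2a+1$ are \emph{partners}. We denote the partner of $u$ by $u^*$.

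A \emph{special edge} is a pair $(u,v)$ of main cities of different classes. In the asymmetric case it is an arc from $u$ to $v$. In the symmetric case it is an undirected edge, and we require $u<v$. Let $E$ be the set of special edges. With $\kappa=\frac12$ in the symmetric case and $\kappa=1$ in the asymmetric case, we have $|E|=\kappa N(N-\ell^2)$.

\begin{definition}
A \emph{label} is a pair of integers $(r,g)$ with $0\le r<2N$ and $-\ell^2\le g<\ell^2$, where $g\ge0$ in the symmetric case. Its \emph{bundle} is
\[
B_{r,g}=\{(u,v)\in E\mid u+v=r,\ \ gp<v-u<(g+1)p\}.
\]
The bundles, some of which are empty, partition $E$. Let $\Pi$ be the set of functions $\pi$ on $E$ that restrict to an ordering of each bundle.
\end{definition}

\begin{example}
For $p=5$ we have $B_{20,1}=\{(7,13),(6,14)\}$. The four endpoints have classes $2,3,1,4$.
\end{example}

\begin{lemma}\label{lem:bundles}
The $2|B|$ endpoints of the edges of a bundle $B$ lie in distinct classes. Moreover, $\ln|\Pi|\ge|E|\ln\frac{p-1}{8e}$.
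\end{lemma}

\begin{proof}
Let $(u,v)\neq(u',v')$ be in $B_{r,g}$, and put $\delta=v-u$ and $\delta'=v'-u'$. The number $u-u'=v'-v=(\delta'-\delta)/2$ is nonzero and has absolute value less than $p$. The numbers $\delta$, $\delta'$ and $v-u'=v'-u=(\delta+\delta')/2$ lie strictly between $gp$ and $(g+1)p$. So none of these differences is divisible by $p$.

There are at most $4N\ell^2$ bundles, so their average size is at least $(p-1)/8$. The second claim follows from $\ln b!\ge b\ln(b/e)$ and the convexity of $b\ln(b/e)$.
\end{proof}

For $\pi\in\Pi$ and $(u,v)\in E$, we define a weight and a height function by
\begin{equation}\label{eq:weights}
a_\pi(u,v)=N^2(u+v)^2+2\pi(u,v),\qquad \varphi(k,r)=N^2kr^2+k(k+1).
\end{equation}
Let $m=\lceil\log_2(3N^5)\rceil$. For $0\le k\le N/2$ and $0\le r<2N$, the number $\varphi(k,r)$ is an even integer in $[0,2^m]$. We store heights in a \emph{register} $\rho=(\rho_0,\rho_0',\dots,\rho_m,\rho_m')\in\{0,1\}^{2m+2}$, whose value is
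\[
\val(\rho)=\sum_{i=0}^m2^i(\rho_i+\rho'_i).
\]

\begin{definition}\label{def:request}
A \emph{request} consists of a label $(r,g)$, a register $\rho$, and $2k\ge0$ main cities of distinct classes, divided into $k$ \emph{tails} and $k$ \emph{heads}, such that:
\begin{enumerate}
\item[(i)] $gp<r-2u<(g+1)p$ for each tail $u$, and $gp<2v-r<(g+1)p$ for each head $v$;
\item[(ii)] the sum of the $2k$ cities is $kr$;
\item[(iii)] $\val(\rho)\le2^m+\varphi(k,r)$.
\end{enumerate}
Its \emph{signal} is the vector formed by the following bits:
\begin{itemize}
\item a \emph{leading bit}, equal to $1$, and the bits of $\rho$;
\item for each ring a \emph{ring bit}, equal to $1$ if the ring contains a tail or a head;
\item for each class $t$ and position $j$ a \emph{tail bit}, equal to $1$ if there is a tail of class $t$ and position $j$, and a \emph{head bit} defined in the same way.
\end{itemize}
Let $Y$ consist of all signals and the zero vector.
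\end{definition}

\begin{lemma}\label{lem:matching}
Given a request, let $X\subseteq E$ be a perfect matching of its $2k$ cities. In the asymmetric case, assume that each arc of $X$ goes from a tail to a head. Then $a_\pi(X)\ge\varphi(k,r)$ for all $\pi\in\Pi$. Equality holds if $X$ is a prefix of $\pi$ in $B_{r,g}$.
\end{lemma}

\begin{proof}
By (ii),
\[
a_\pi(X)=N^2kr^2+N^2\sum_{(u,v)\in X}(u+v-r)^2+2\pi(X).
\]
If the middle sum is nonzero we are done, because $N^2\ge k(k+1)$. Otherwise every edge of $X$ has sum $r$. In the symmetric case, (i) says that tails are smaller than $r/2$ and heads are larger. So in both cases each $(u,v)\in X$ has $u$ a tail, and (i) gives $X\subseteq B_{r,g}$. Now apply Lemma~\ref{lem:staircase}.
\end{proof}

The set $Y$ is the set of outputs of a circuit of size $O(p\ell\ln^2N)$. Indeed, let the input consist of $r$, $g$, $\rho$ and, for each class, a status (unused, tail or head) and two numbers $i,j$ in binary. Checking that the input is a request takes $O(p)$ arithmetic operations on numbers with $O(\ln N)$ bits. Each of the $3p\ell$ ring, tail and head bits is computed with $O(\ln N)$ gates. The circuit outputs the signal if the check succeeds, and zero otherwise.

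We fix the set partitioning system that Lemma~\ref{lem:circuit} gives for $Y$, and denote its variables by $\xi_1,\dots,\xi_K$.

\subsection{A face of the traveling salesman polytope}

A tour has at most $|U|-1$ edges inside a nonempty proper subset $U$ of the cities. If equality holds, we say that $U$ is \emph{contiguous}: the tour then runs through $U$ along a single path. Forbidding some edges and requiring some sets to be contiguous defines a face of the polytope. We now define a face $Q$ in this way, first in the asymmetric case. All arcs that are not mentioned are forbidden.

\smallskip
\noindent\emph{Main cities.}
All special edges are allowed. In each ring, the cities in positions $j$ and $j+1$ modulo $\ell$ are joined in both directions. Each ring is required to be contiguous, and so is each pair of cities in positions $2a+1$ and $2a+2$ modulo $\ell$ of a ring. A tour therefore uses all edges of the ring except one, which joins two partners $u$ and $u^*$. It has exactly two other edges meeting the ring, one at $u$ and one at $u^*$. We write $u^*\leadsto u$ for the path through the whole ring from $u^*$ to $u$.

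\smallskip
\noindent\emph{Equations.}
For each equation with $c$ variables, take a directed cycle on $c$ new cities and require it to be contiguous. Assign one of its cities to each of the $c$ variables. A tour that enters the cycle at some city goes around it and leaves from the preceding city.

\smallskip
\noindent\emph{Variables.}
Take new cities $w_1,\dots,w_K$, and put $w_{K+1}=w_1$. The \emph{bypass} of $\xi_a$ is the arc $w_a\to w_{a+1}$. The \emph{track} of $\xi_a$ is a path from $w_a$ to $w_{a+1}$ that visits, in a fixed order, the cycles of the equations containing $\xi_a$. It enters each of them at the city assigned to $\xi_a$ and goes around it. The arcs of all bypasses and tracks are allowed, with the following changes.

\smallskip
\noindent\emph{Connections.}
For three kinds of variables, the first arc $\alpha\to\beta$ of the track is removed and replaced.
\begin{enumerate}
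\item[(C1)] For the variable $\bar z$ of a ring bit, allow the arc from $\alpha$ to position $0$ of that ring and the arc from position $1$ of that ring to $\beta$.
\item[(C2)] For the variable $\bar z$ of the head bit $(t,j)$, take a new city $h_{t,j}$ and allow the arcs $\alpha\to h_{t,j}\to\beta$. Allow also $v^*\to h_{t,j}$ for each main city $v$ of class $t$ and position~$j$.
\item[(C3)] For the variable $z$ of the tail bit $(t,j)$, allow $\alpha\to u^*$ for each main city $u$ of class $t$ and position $j$. Allow also $h_{t',j'}\to\beta$ for all $t',j'$.
\end{enumerate}
We call all the new cities \emph{control cities}. There are $O(p\ell\ln^2N)$ of them.

\smallskip
\noindent\emph{The symmetric case.}
Replace each control city $c$ by two cities $c^-$ and $c^+$, joined by an edge that every tour must use. Attach the arcs entering $c$ to $c^-$ and the arcs leaving $c$ to $c^+$, and then forget all directions. The main cities are not doubled. The contiguous set of an equation now contains both copies of its cities. A tour still uses exactly one arc entering and one arc leaving each control city, and all but one of the arcs of each equation cycle. These are the only facts about control cities used in the next proof, so we keep the directed terminology.

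\begin{lemma}\label{lem:tours}
Given a tour in $Q$, put $\xi_a=0$ if it uses the bypass of $\xi_a$, and $\xi_a=1$ otherwise. Then $\xi$ solves the set partitioning system. If $z=0$, the tour has no special edge. If $z$ is the signal of a request, the special edges of the tour form a perfect matching of the cities of this request, directed from tails to heads in the asymmetric case.
\end{lemma}

\begin{proof}
The only arcs entering $w_{a+1}$ are the bypass and the last arc of the track of $\xi_a$. So this last arc is used if and only if $\xi_a=1$. The tour leaves an equation cycle along the track of $\xi_a$ if and only if it enters that cycle at the city assigned to $\xi_a$. Going backwards along the track, we find that the tour enters each of these cycles at the city assigned to $\xi_a$ if and only if $\xi_a=1$. Each cycle is entered exactly once, so $\xi$ is a solution.

For a variable in (C1)--(C3), it follows that the tour uses a replacement arc into $\beta$ if and only if the variable equals $1$. The same holds for the replacement arcs out of $\alpha$, since the only other arc leaving $\alpha$ is the bypass.

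Call a ring \emph{open} if its ring bit in $z$ is $1$. A ring that is not open is joined to the rest of the tour by the two arcs of (C1) and by nothing else. This settles the case $z=0$.

Now let $z$ be the signal of a request. An open ring uses neither arc of (C1). It contains exactly one city $u$ of the request, and it is the only open ring in its class. Among the tail and head bits of this class, only the one given by $u$ equals $1$. Tail and head bits equal to $0$ contribute no arc at a main city: in (C3) the city $\alpha$ uses its bypass, and in (C2) the city $h_{t,j}$ is entered from $\alpha$.

If $u$ is a tail, the tour uses an arc of (C3) from the corresponding $\alpha$ to an open ring of the class of $u$. This arc must be $\alpha\to u^*$. If $u$ is a head, the corresponding $h_{t,j}$ is not entered from $\alpha$, so it is entered from an open ring of class $t$. This arc must be $u^*\to h_{t,j}$. In both cases it is the only edge of the tour between the ring and a control city. The other edge joining the ring to the rest of the tour is therefore a special edge at $u$. In the asymmetric case it leaves $u$ if $u$ is a tail, and enters $u$ if $u$ is a head.
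\end{proof}

We call a pair $(X,\rho)$ \emph{feasible} if $X\subseteq B_{r,g}$ and $\val(\rho)\le2^m+\varphi(|X|,r)$ for some label $(r,g)$. By Lemma~\ref{lem:bundles}, it gives a request with a tail $u$ and a head $v$ for each $(u,v)\in X$. Let $y(X,\rho)$ be the signal of this request. Each ring, tail or head bit of $y(X,\rho)$ counts the edges of $X$ in a fixed subset of $E$. Hence $y(X,\rho)$ is an affine function of $\rho$ and of the incidence vector of $X$ in $\RR^E$.

\begin{lemma}\label{lem:twotours}
For each feasible pair $(X,\rho)$ there are tours $\tau^0(X,\rho)$ and $\tau^1(X,\rho)$ in $Q$ such that:
\begin{enumerate}
\item[(a)] $\tau^0(X,\rho)$ has $z=0$;
\item[(b)] $\tau^1(X,\rho)$ has $z=y(X,\rho)$, and its set of special edges is $X$;
\item[(c)] the difference of incidence vectors $\tau^1(X,\rho)-\tau^0(X,\rho)$ is given by a single affine function of $(X,\rho)\in\RR^E\times\RR^{2m+2}$.
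\end{enumerate}
\end{lemma}

\begin{proof}
Let $y=y(X,\rho)$, and take the solutions $\xi^0(y)$ and $\xi^1(y)$ of Lemma~\ref{lem:circuit}. For each of them, go through $w_1,\dots,w_K$ in order, using the tracks of the variables equal to $1$ and the bypasses of the others. In a track of type (C1), go from $\alpha$ to $\beta$ through the whole ring. In a track of type (C2), go through $h_{t,j}$. Tracks of type (C3) occur only for $\xi^1(y)$, once for each $(u,v)\in X$. There we use the path
\[
\sigma_{(u,v)}\colon\quad\alpha\to u^*\leadsto u\to v\leadsto v^*\to h_{t',j'}\to\beta,
\]
where $t'$ and $j'$ are the class and the position of $v$. These paths visit exactly the rings and the cities $h_{t',j'}$ that the tracks of types (C1) and (C2) omit. Each equation cycle is visited once. So we obtain tours in $Q$ satisfying (a) and (b).

Their incidence vectors are $A(\xi^0(y))$ and $A(\xi^1(y))+\sum_{e\in X}\sigma_e$, where $A$ is a fixed affine map and $\sigma_e$ depends only on $e$. Now (c) follows from Lemma~\ref{lem:circuit}(b).
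\end{proof}

\subsection{One facet for each choice of orderings}

The bits of $z$ are affine functions on $Q$, since each is $1$ minus the coordinate of a bypass. Let $z_*$ be the leading bit of $z$ and $\rho(z)$ its register. For $\pi\in\Pi$ define
\begin{equation}\label{eq:F}
F_\pi(x)=\sum_{e\in E}a_\pi(e)\,x_e+2^mz_*-\val(\rho(z)).
\end{equation}

\begin{proposition}\label{prop:lower}
We have $f(Q)\ge|\Pi|$.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:separate} to the functions $F_\pi$ and the vertex $\tau^1(\emptyset,0)$, at which each of them equals $2^m$. By Lemma~\ref{lem:tours}, the function $F_\pi$ vanishes on the tours in $Q$ with $z=0$. On the other tours in $Q$ it is nonnegative, by Lemmas~\ref{lem:tours} and~\ref{lem:matching} and condition (iii) of Definition~\ref{def:request}.

Let $\pi\ne\pi'$, and let $G$ be an affine function vanishing on $Q_\pi\cup Q_{\pi'}$. Then $G$ vanishes on all the tours $\tau^0(X,\rho)$. By Lemma~\ref{lem:twotours}(c), there are real numbers $\lambda,\omega_i,\omega'_i$ and a vector $b\in\RR^E$ such that
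\begin{equation}\label{eq:G}
G(\tau^1(X,\rho))=b(X)+2^m\lambda-\sum_{i=0}^m(\omega_i\rho_i+\omega'_i\rho'_i)
\end{equation}
for all feasible pairs. We have to show that $\lambda=0$.

First take $X=\emptyset$ and any register of value $2^m$. Then $F_\pi$ vanishes at $\tau^1(\emptyset,\rho)$, and so does $G$. The two registers with a single nonzero bit give $\omega_m=\omega'_m=2^m\lambda$. For $0\le i<m$, the identity $2^m=2^i+2^i+\sum_{i<j<m}2^j$ gives
\[
\omega_i+\omega_i'+\sum_{i<j<m}\omega_j=2^m\lambda,
\]
and here any $\omega_j$ in the sum may be replaced by $\omega'_j$. The case $i=0$ shows that $\omega_j=\omega'_j$ for $0<j<m$. Downward induction then gives
\begin{equation}\label{eq:omega}
\omega_i=\omega'_i=2^i\lambda\qquad\text{for }1\le i\le m.
\end{equation}

Next let $X$ be a prefix of $\pi$ in a bundle $B_{r,g}$. The number $2^m+\varphi(|X|,r)$ is even and at most $2^{m+1}$, so it is the value of a register $\rho$ with $\rho_0=\rho'_0=0$. By Lemma~\ref{lem:matching}, the function $F_\pi$ vanishes at $\tau^1(X,\rho)$. Equations~\eqref{eq:G} and~\eqref{eq:omega} give
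\[
b(X)=\lambda\,\varphi(|X|,r)=\lambda\,a_\pi(X).
\]
Comparing consecutive prefixes in each bundle, we get $b=\lambda a_\pi$. In the same way $b=\lambda a_{\pi'}$. Since $a_\pi\ne a_{\pi'}$, it follows that $\lambda=0$.
\end{proof}

\begin{theorem}\label{thm:tsp}
Let $(P_n,\kappa)$ be $(\STSP_n,\frac12)$ or $(\ATSP_n,1)$. Then
\[
\kappa n^2\ln n-O(n^2\ln\ln n)\le\ln f(P_n)\le\kappa n^2\ln n+O(\ln n).
\]
\end{theorem}

\begin{proof}
The upper bound follows from Proposition~\ref{prop:upper}, since $\dim P_n\le\kappa n^2$.

For $N\le n$, the construction uses at most $\ell^2p+Cp\ell\ln^2n$ cities, where $C$ is an absolute constant. Take $\ell=2\lceil\ln^3n\rceil$, and take the largest $p$ for which this bound is at most $n$. Then
\[
N=n\bigl(1-O(1/\ln n)\bigr)\qquad\text{and}\qquad\ln p=\ln n-O(\ln\ln n).
\]
To obtain exactly $n$ cities, replace $w_1$, or the edge $w_1^-w_1^+$ in the symmetric case, by a path of suitable length that every tour must use. This does not change $Q$ up to affine isomorphism. By~\eqref{eq:face}, Proposition~\ref{prop:lower} and Lemma~\ref{lem:bundles},
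\[
\ln f(P_n)\ge\kappa N(N-\ell^2)\ln\frac{p-1}{8e}=\kappa n^2\ln n-O(n^2\ln\ln n).\qedhere
\]
\end{proof}

\section{Cayley embeddings and facets of the cut polytope}\label{sec:cut}

The height function of Lemma~\ref{lem:staircase} is quadratic, and quadratic functions are exactly the affine functions on a cut polytope. We therefore need neither a circuit nor a register here.

\subsection{Background on correlation polytopes}

The \emph{correlation polytope} $\COR_n$ is the convex hull of the points $(x_ix_j)_{1\le i\le j\le n}$ for $x\in\{0,1\}^n$. It is linearly isomorphic to $\CUT_{n+1}$; see De Simone~\cite{DS} or~\cite{DL}. Affine functions on $\COR_n$ correspond to polynomials of degree at most two on $\{0,1\}^n$.

Write $n=2b+m$ with $b\ge4$ and $m\ge3$. Split the variables into $s,t\in\{0,1\}^b$ and $x\in\{0,1\}^m$, and let $S,T\subseteq[b]$ be the supports of $s$ and $t$. Let $Q$ be the face of $\COR_n$ on which the nonnegative polynomial
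\[
(|S|-|T|)^2+(x_1+\dots+x_m-1)^2
\]
vanishes. Put $Z=\{(S,T)\mid|S|=|T|\}$. The vertices of $Q$ are indexed by $Z\times[m]$, that is, by the vertices of the Cayley embedding of $m$ copies of the convex hull of $Z$. The affine functions on $Q$ are exactly the functions
\begin{equation}\label{eq:cayley}
G(S,T,i)=H(S,T)+L_i(S,T),
\end{equation}
where $H$ is quadratic in $(s,t)$ and each $L_i$ is affine in $(s,t)$. So the $m$ copies share a height function $H$, and each copy has its own affine function.

\subsection{The Cayley construction}

We consider the functions
\begin{equation}\label{eq:cutF}
F(S,T,i)=a^i(S)+c^i(T)-\binom{|S|+1}{2},
\end{equation}
with vectors $a^i,c^i\in\RR^b$ chosen as follows. Let $\iota$ be the identity ordering of $[b]$. Fix an ordering $\eta$ in which $2$ comes first and $3$ comes last. For the first three copies we take
\[
(a^1,c^1)=(\iota,0),\qquad(a^2,c^2)=(\eta,0),\qquad(a^3,c^3)=(0,\iota).
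\]
For each $i\ge4$ we choose arbitrary orderings $\pi_i,\sigma_i$ of $[b]$ and take
\[
a^i(j)=\lfloor\pi_i(j)/2\rfloor,\qquad c^i(j)=\lceil\sigma_i(j)/2\rceil.
\]
In every copy, the $k$-th smallest entry of $a^i$ and the $k$-th smallest entry of $c^i$ add up to $k$. Hence $F\ge0$ on $Q$, as in Lemma~\ref{lem:staircase}. Equality holds at $(S,T,i)$ exactly when $S$ and $T$ minimize $a^i$ and $c^i$ among the sets of their size.

The first three copies determine the height function up to scale.

\begin{lemma}\label{lem:rigid}
If a function $G$ as in~\eqref{eq:cayley} vanishes at all zeros of $F$, then $H$ agrees on $Z$ with a multiple of $|S|^2$ plus an affine function.
\end{lemma}

\begin{proof}
We may assume that $H$ is multilinear. We have $G([2],T,1)=0$ for all sets $T$ of size two. So there is a vector $\beta\in\RR^b$ such that the coefficient of $t_lt_{l'}$ in $H$ is $\beta(l)+\beta(l')$ for all $l\neq l'$. On $Z$ we have
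\[
\sum_{l<l'}(\beta(l)+\beta(l'))\,t_lt_{l'}=(|T|-1)\beta(T)=(|S|-1)\beta(T).
\]
We can thus remove all monomials $t_lt_{l'}$ from $H$ without creating monomials $s_js_{j'}$. The third copy removes the monomials $s_js_{j'}$ in the same way. After moving affine terms into the functions $L_i$, we may assume that $H=\sum_{j,l}\gamma_{jl}s_jt_l$.

Let $\varepsilon_l$ be the coefficient of $t_l$ in $L_1$. For $1\le k\le b-1$, the function $T\mapsto G([k],T,1)$ is affine and vanishes on all sets of size $k$. So its coefficients $\varepsilon_l+\sum_{j\le k}\gamma_{jl}$ do not depend on $l$. Comparing consecutive values of $k$, we see that $\gamma_{jl}$ does not depend on $l$ when $j\notin\{1,b\}$. The second copy gives the same conclusion when $j\notin\{2,3\}$. Since $b\ge4$, it holds for all $j$. By the symmetric argument, the third copy shows that $\gamma_{j2}$ does not depend on $j$. Hence all $\gamma_{jl}$ are equal, and $H$ is a multiple of $|S|\,|T|$, which equals $|S|^2$ on $Z$.
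\end{proof}

\begin{proposition}\label{prop:cutfacets}
Each function $F$ in~\eqref{eq:cutF} defines a facet of $Q$. Consequently,
\[
f(\COR_{2b+m})\ge\bigl((b!)^2/2^b\bigr)^{m-3}.
\]
\end{proposition}

\begin{proof}
The function $F$ is not identically zero on $Q$. Let $G$ be an affine function vanishing at all zeros of $F$. We show that $G$ is a multiple of $F$ on $Q$. By Lemma~\ref{lem:rigid}, after subtracting a multiple of $F$ we may assume that $H=0$. It remains to show that each $L_i$ is a multiple of $|S|-|T|$.

For $i=1,2$, the function $L_i$ vanishes whenever $S$ is a prefix of the ordering $a^i$ and $T$ is any set of the same size. Sets of size one show that all variables $t_l$ have the same coefficient. Subtracting a multiple of $|S|-|T|$ leaves an affine function of $s$ that vanishes on all prefixes, and this function is zero. The case $i=3$ is symmetric.

For $i\ge4$, let $u_k$ and $v_k$ be the coefficients in $L_i$ of the variables $s_j$ and $t_l$ with $\pi_i(j)=\sigma_i(l)=k$. The function $L_i$ vanishes on pairs of prefixes of equal size. So its constant term is zero, and $u_k+v_k=0$ for all $k$. If $k<b$ is even, the elements in places $k$ and $k+1$ of $\pi_i$ have the same weight in $a^i$. Exchanging them in the prefix of size $k$ gives another zero of $F$, so $u_k=u_{k+1}$. If $k<b$ is odd, the same argument for $\sigma_i$ gives $v_k=v_{k+1}$. Thus $u_1=\dots=u_b=-v_1=\dots=-v_b$, as required.

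Suppose that two functions of the form~\eqref{eq:cutF} define the same facet. They are proportional on $Q$ and agree on the first copy, so they are equal on $Q$. Their pairs $(a^i,c^i)$ then differ by a multiple of $(1,\dots,1,-1,\dots,-1)$. For $i\ge4$ this multiple is zero, because the smallest entry of $a^i$ is always $0$. Each pair $(a^i,c^i)$ with $i\ge4$ comes from at most $2^b$ pairs of orderings. The bound follows from~\eqref{eq:face}.
\end{proof}

\begin{theorem}\label{thm:cut}
We have $\frac14n^2\ln n-O(n^2)\le\ln f(\CUT_n)\le\frac34n^2\ln n+O(n^2)$.
\end{theorem}

\begin{proof}
The upper bound is in Proposition~\ref{prop:upper}. For the lower bound, apply Proposition~\ref{prop:cutfacets} with $b=\lfloor n/4\rfloor$ and $m=n-1-2b$.
\end{proof}

The \emph{Bell polytope} for two parties with $n$ binary measurements each is the convex hull of the points $(x_i,\,y_j,\,x_iy_j)_{i,j\in[n]}$ for $x,y\in\{0,1\}^n$. Its facets are the tight Bell inequalities; see Pitowsky~\cite{Pi}.

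\begin{corollary}
The Bell polytope for two parties with $n$ binary measurements each has $n^{\Theta(n^2)}$ facets.
\end{corollary}

\begin{proof}
The face on which $\sum_i(x_i+y_i-2x_iy_i)$ vanishes is given by $x=y$, and is isomorphic to $\COR_n$. This gives the lower bound. Lemma~\ref{lem:volume} with $d=n^2+2n$ gives the upper bound.
\end{proof}

\section{Further directions}\label{sec:further}

\subsubsection*{The constant for the cut polytope}
Theorem~\ref{thm:cut} determines the order of $\ln f(\CUT_n)$ but not its leading constant. Our construction varies the coefficients of about half of the pairs of variables, and each contributes about $\ln n$. Does $\ln f(\CUT_n)/(n^2\ln n)$ converge, and is the limit $\frac12$?

\subsubsection*{The second term for tours}
The error $O(n^2\ln\ln n)$ in Theorem~\ref{thm:tsp} arises because the bundles are shorter than $n$ by a power of $\ln n$. We do not know whether it can be replaced by $O(n^2)$.

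\subsubsection*{Explicit inequalities}
The inequalities given by~\eqref{eq:F} and~\eqref{eq:cutF} have coefficients bounded by a polynomial in $n$, but we use them only on a face. Our proofs do not control the coefficients of the resulting facets of the whole polytope. It would be interesting to know whether the facets with polynomially bounded integer coefficients already account for the growth in Theorem~\ref{thm:main}.

\end{document}
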